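\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{Theorem}[definition]{Theorem}
\newtheorem{Proposition}[definition]{Proposition}
\newtheorem{Lemma}[definition]{Lemma}
\newtheorem{Corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newtheorem{exm}[definition]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\HH}{\mathcal H}
\newcommand{\Lie}{\mathcal L}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Non-degeneracy of compact Cauchy horizons\\ and the Isenberg--Moncrief conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

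\begin{abstract}
We prove that the timelike (strong) energy condition rules out degenerate compact Cauchy
horizons: no generator of a compact future Cauchy horizon is future complete. This holds in
all dimensions $n\ge3$, for metrics of regularity $C^{1,1}$, and without assumptions on the
topology of the horizon or on the orbits of its generators. Non-degeneracy was the remaining
hypothesis in the work on the Isenberg--Moncrief conjecture. Combining our result with
theorems of Petersen and R\'acz and of Petersen, we conclude that every compact Cauchy horizon
in a smooth vacuum spacetime is a Killing horizon. The proof has two parts. Riccati comparison
for regularised metrics shows that in a spatially closed $C^1$-spacetime the volume grows at
least linearly with proper time. On the other hand, a complete generator can be deformed into
arbitrarily long timelike curves in a region of finite volume.

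\vskip 1em
\noindent\emph{Keywords:} Cauchy horizons, surface gravity, strong cosmic censorship,
regularisation, volume comparison

\medskip
\noindent\emph{MSC2020:} 83C75, 53C50
\end{abstract}

\section{Introduction}\label{sec:intro}

A Cauchy horizon bounds the part of a spacetime that is determined by initial data, and
according to strong cosmic censorship it should occur only in exceptional situations. The
classical spatially closed examples, the Taub--NUT and the Misner spacetimes, have compact
horizons, and both are symmetric. The conjecture of Isenberg and Moncrief, which goes back to
\cite{MI83}, says that this is always so: \emph{a vacuum spacetime with a compact Cauchy
horizon admits a Killing vector field that is tangent to the generators of the horizon.}

\medskip

The first results concerned analytic metrics and closed generators \cite{MI83,IM85}.
Analyticity was removed by Friedrich, R\'acz and Wald \cite{FRW}, and generators that fill
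$2$-tori were treated in \cite{MI20}. Larsson \cite{Lar} and Minguzzi \cite{Min15} showed
that compact Cauchy horizons are smooth under the null energy condition. Petersen and R\'acz
\cite{PR} then constructed the Killing field for smooth metrics and arbitrary generators,
provided that the surface gravity can be normalised to a non-zero constant, and Petersen
\cite{Pet} extended it across the horizon. Finally, Reiris and Bustamante \cite{RB} and
Gurriaran and Minguzzi \cite{GM} proved that this normalisation is possible if the horizon is
\emph{non-degenerate}, i.e., if it has an incomplete generator.

These works leave open the \emph{degenerate} case, in which all generators are complete.
Moncrief and Isenberg could exclude it for analytic metrics with closed generators on certain
topologies, and they suspected that it does not occur in (electro-)vacuum, see the discussion
in \cite{MI20}. The preprint \cite{HM} addresses the normalisation of the surface gravity of
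degenerate horizons. To the best of our knowledge, the question whether such horizons exist
in vacuum has remained open even for analytic metrics in four dimensions.

In this paper we show that they do not exist. We use no field equations, only the inequality
$\Ric(X,X)\ge0$ for timelike $X$, and it suffices that the metric is $C^{1,1}$. The
Isenberg--Moncrief conjecture for smooth vacuum spacetimes follows.

\medskip

The degenerate case presents the following difficulties.
\begin{itemize}
\item[(a)] The horizon is totally geodesic and the tidal force operator of its generators
vanishes. Hence there is no focusing along the generators.
\item[(b)] Expansions at the horizon cannot decide the question. There are degenerate compact
Cauchy horizons at which the metric is flat to infinite order, see Example \ref{ex:models}.
\item[(c)] The generators need not close, so there is in general no quotient manifold on which
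to pose an elliptic problem.
\end{itemize}

Our treatment of non-smooth metrics follows the proof of the $C^1$-Hawking--Penrose theorem by Kunzinger,
Ohanyan, Schinnerl and Steinbauer \cite{KOSS}, which builds on \cite{CG,G20}. There, too, one
has to exclude a complete geodesic along which no focusing argument is available. The
focusing is carried out instead along maximisers of smooth metrics with narrower light cones,
by a Riccati comparison that tolerates a small violation of the energy condition. In the
present problem we first trade the complete generator for long timelike curves below the
horizon, and then apply this scheme to the timelike maximisers that end on these curves. The
comparison now yields a lower bound for the volume rather than conjugate points. Since the
maximisers do not have to approach a prescribed geodesic, the non-branching assumption of
\cite{KOSS} is not needed.

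\medskip

We recall the regularisation in Section \ref{sec:reg}. In Section \ref{sec:vol} we prove that
a spatially closed $C^1$-spacetime of finite future volume has bounded lifetime. This is a
Lorentzian counterpart of the linear volume growth theorem of Calabi and Yau \cite{Yau}, and
the idea of comparing volumes from a distant point is taken from the proof of that theorem in
\cite{CGT}. For Lorentzian volume comparison see \cite{TG} and, in low regularity,
\cite{BC,BSC}. A related inequality between area, distance and volume is proved in \cite{CM},
and finite volume is studied as a notion of singularity in \cite{GH}.

In Section \ref{sec:null} we deform imprisoned null geodesics into long timelike curves. The
variation is of the type used in \cite[Prop.\ 6.4.4, Lem.\ 8.5.5]{HE} and \cite{Min14}, where
it is applied to incomplete geodesics in order to contradict a causality assumption. We apply
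it to long geodesics and keep track of the proper time. Section \ref{sec:kappa} deals with
the surface gravity. The main results are Theorems \ref{thm:main}, \ref{thm:smooth} and
\ref{thm:IM}, and the causality theory they require is contained in Appendix \ref{app}.

\medskip

We end this introduction with our conventions. Manifolds are smooth, Hausdorff and second
countable. A spacetime $(M,g)$ is connected, has dimension $n\ge3$ and signature
$(-,+,\dots,+)$, and the prefixes $C^1$ and $C^{1,1}$ refer to the local regularity of $g$.
We fix a complete smooth Riemannian metric $h$ and a smooth future directed timelike vector
field $T$ with $\|T\|_h=1$, and denote the (complete) flow of $T$ by $\Phi$. Causal notation
follows \cite{ON}. The time separation is $d_g$, and $d_g(\Sigma,q):=\sup_{p\in\Sigma}d_g(p,q)$.
We write $g_1\prec g_2$ if all $g_1$-causal vectors are $g_2$-timelike.

A \emph{partial Cauchy hypersurface} is a closed, connected, acausal topological hypersurface
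$S$. Here closed means closed as a subset. Its Cauchy development is
$D(S)=D^+(S)\cup D^-(S)$ and its future Cauchy horizon is
$H^+(S)=\overline{D^+(S)}\setminus I^-(D^+(S))$. By a \emph{compact Cauchy horizon} we mean a
non-empty compact set of the form $\HH=H^+(S)$. Its \emph{generators} are the null geodesics
in $\HH$ that cannot be extended within $\HH$. All results hold for past horizons after
reversing the time orientation.

\section{Regularisation and the energy condition}\label{sec:reg}

For a $C^1$-metric the Ricci tensor is a tensor distribution, see \cite[Sec.\ 2.1]{KOSS}.

\begin{definition}[Timelike energy condition]
A $C^1$-spacetime satisfies the \emph{timelike energy condition} on an open set $U$ if
$\Ric(X,X)$ is a non-negative distribution for each smooth timelike vector field $X$ on $U$.
\end{definition}

For smooth metrics this is the usual pointwise condition. It holds in vacuum and, more
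generally, for solutions of the Einstein equations with cosmological constant $\Lambda\le0$
whose matter obeys the strong energy condition, e.g., in electrovacuum. We will use it through
the following result, see \cite[Lem.\ 4.2, Lem.\ 4.6]{G20} and \cite[Sec.\ 2.2, 2.3]{KOSS}.

\begin{Lemma}\label{lem:reg}
Let $(M,g)$ be a $C^1$-spacetime satisfying the timelike energy condition. There are smooth
Lorentzian metrics $g_\eps\prec g$, time oriented compatibly with $g$, such that $g_\eps\to g$
in $C^1_{\mathrm{loc}}$ as $\eps\to0$ and the following holds. Given a compact set $K$ and
$C,\delta>0$, for all sufficiently small $\eps$ we have
\[
\Ric[g_\eps](X,X)>-\delta\quad\text{for all $X\in TM|_K$ with $g(X,X)\le-\tfrac12$ and
$\|X\|_h\le C$.}
\]
\end{Lemma}

This estimate only concerns compact sets of timelike vectors, so we have to control the
velocities of the geodesics to which it is applied.

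\begin{Lemma}\label{lem:geod}
Suppose in addition that $(M,g)$ is globally hyperbolic, and let $K$ be compact.
\begin{enumerate}
\item There is $B>0$ such that, for all small $\eps$, every $g_\eps$-causal curve in $K$ has
$g_\eps$-length at most $B$.
\item Let $\delta>0$. For all small $\eps$, every timelike $g_\eps$-geodesic
$\sigma:[0,l]\to K$ of $g_\eps$-unit speed with $l\ge1$ satisfies
$\Ric[g_\eps](\dot\sigma,\dot\sigma)>-\delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:gh}(i) the $h$-lengths of $g$-causal curves in $K$ are bounded by some
$B_0$. This applies to $g_\eps$-causal curves, and (i) follows since the $g_\eps$ are uniformly
bounded on $K$.

For small $\eps$ the difference of the Levi-Civita connections of $g_\eps$ and $h$ is bounded
on $K$ by a constant $C_0$. The geodesic equation therefore gives
$|\frac{d}{ds}\log\|\dot\sigma\|_h|\le C_0\|\dot\sigma\|_h$, so that any two values of
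$\|\dot\sigma\|_h$ differ at most by the factor $e^{C_0B_0}$. As $l\ge1$, the smallest value is
at most $B_0$. Thus $\|\dot\sigma\|_h\le B_0e^{C_0B_0}$. By uniform convergence on $K$ this
implies $g(\dot\sigma,\dot\sigma)\le-\frac12$ for small $\eps$, independently of $\sigma$, and
Lemma \ref{lem:reg} applies.
\end{proof}

\section{Volume growth}\label{sec:vol}

We begin with a comparison result for smooth metrics. It allows for a violation of the energy
condition that is small in terms of the length of the geodesics involved.

\begin{Lemma}\label{lem:comp}
Let $(M,g)$ be a smooth globally hyperbolic spacetime, $q\in M$ and $l\ge2$. Let $A$ be an open
set with $l-1\le d_g(x,q)\le l$ for all $x\in A$. Suppose that
$\Ric(\dot\sigma,\dot\sigma)\ge-l^{-2}$ along every maximising unit speed geodesic $\sigma$
from a point of $A$ to $q$. Then
\[
\Vol_g\big(J^+(A)\cap J^-(q)\big)\ge 8^{-n}\,l\,\Vol_g(A).
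\]
\end{Lemma}

\begin{proof}
For a past directed unit timelike vector $v\in T_qM$ let $s(v)$ be the supremum of all $t$ such
that the geodesic with initial velocity $v$ exists and maximises on $[0,t]$. The map
$(t,v)\mapsto\exp_q(tv)$ is a diffeomorphism from the open set $\{0<t<s(v)\}$ onto a subset of
$I^-(q)$ of full measure, cf.\ \cite[Ch.\ 9]{BEE}, \cite{TG}. In these coordinates the volume
element is $\det\mathcal A(t,v)\,dt\,dv$, where $dv$ is the measure of the unit hyperboloid and
$\mathcal A$ is the normal Jacobi tensor with $\mathcal A(0)=0$, $\dot{\mathcal A}(0)=\mathrm{id}$.
Set
\[
A_v:=\{t\in(0,s(v)):\exp_q(tv)\in A\}\subseteq[l-1,l].
\]

Fix $v$ and $t_1\in A_v$. The self-adjoint operator $\mathcal B=\dot{\mathcal A}\mathcal A^{-1}$
solves the Riccati equation $\dot{\mathcal B}+\mathcal B^2+R=0$ on $(0,t_1]$, with $R$ the tidal
force operator. We take the trace and use
$\mathrm{tr}(\mathcal B^2)\ge(\mathrm{tr}\,\mathcal B)^2/(n-1)$. For
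$y:=(\det\mathcal A)^{1/(n-1)}$ this gives
\[
\ddot y\le-\frac{\mathrm{tr}\,R}{n-1}\,y\le l^{-2}y\qquad\text{on }(0,t_1].
\]
Hence $\dot y\sinh(t/l)-l^{-1}y\cosh(t/l)$ is non-increasing. It tends to $0$ as $t\to0$, so
$y/\sinh(t/l)$ is non-increasing as well. For $t\in[l/4,l/2]$ we have $t\le l-1\le t_1\le l$, and
therefore
\[
y(t)\ge\frac{\sinh(1/4)}{\sinh 1}\,y(t_1)\ge\frac18\,y(t_1).
\]
Since $A_v$ has measure at most $1$, we obtain, whenever $A_v\neq\emptyset$,
\[
\int_{l/4}^{l/2}\det\mathcal A(t,v)\,dt\ \ge\ \frac l4\,8^{1-n}\sup_{t\in A_v}\det\mathcal A(t,v)
\ \ge\ 8^{-n}\,l\int_{A_v}\det\mathcal A(t,v)\,dt .
\]
The points $\exp_q(tv)$ occurring on the left lie in $J^+(A)\cap J^-(q)$. Integration over the
open set $\{v:A_v\ne\emptyset\}$ proves the claim.
\end{proof}

To exploit this lemma as $l\to\infty$ we need a set $A$ of fixed size on which $d_g(\cdot,q)$
varies by at most $1$. This is where a compact Cauchy hypersurface enters: maximisers from it
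start orthogonally, so their initial directions cannot approach the light cone.

\begin{Theorem}[Linear volume growth]\label{thm:vol}
Let $(M,g)$ be a $C^1$-spacetime that satisfies the timelike energy condition and has a smooth,
compact, spacelike Cauchy hypersurface $\Sigma$. Then there are $c,L_0>0$ such that
\[
\Vol_g\big(J^+(\Sigma)\cap J^-(q)\big)\ge c\,d_g(\Sigma,q)\qquad\text{whenever }
d_g(\Sigma,q)\ge L_0 .
\]
\end{Theorem}

\begin{proof}
If not, there are points $q_j$ such that $L_j:=d_g(\Sigma,q_j)$ and
$K_j:=J^+(\Sigma)\cap J^-(q_j)$ satisfy
\begin{equation}\label{eq:contra}
L_j\ge4,\qquad \Vol_g(K_j)/L_j\to0 .
\end{equation}
By Lemma \ref{lem:gh}(i), $K_j$ is compact and $L_j$ is finite. Let $g_\eps$ be as in Lemma
\ref{lem:reg}. (If $g$ is smooth, the argument also works with $g_\eps=g$.) Since
$g_\eps\prec g$, the hypersurface $\Sigma$ is spacelike and Cauchy for $g_\eps$, and all
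$g_\eps$-causal curves from $\Sigma$ to $q_j$ lie in $K_j$.

\smallskip
\emph{Choice of the metrics.} Fix $j$. By Lemma \ref{lem:gh}(ii) there is a timelike $C^2$-curve
from $\Sigma$ to $q_j$ of length greater than $L_j/2$. For small $\eps$ it is $g_\eps$-timelike
and its $g_\eps$-length still exceeds $L_j/2$. Let $B_j$ be the constant of Lemma
\ref{lem:geod}(i) for $K_j$, and apply Lemma \ref{lem:geod}(ii) with $\delta=B_j^{-2}$. We find
$\eps_j<1/j$ such that $g_j:=g_{\eps_j}$ and $l_j:=d_{g_j}(\Sigma,q_j)\le B_j$ have the
following properties:
\begin{itemize}
\item[(1)] $l_j\ge L_j/2\ge2$.
\item[(2)] $\Ric[g_j](\dot\sigma,\dot\sigma)\ge-l_j^{-2}$ along all unit speed timelike
$g_j$-geodesics $\sigma$ in $K_j$ of length at least $1$.
\item[(3)] $\frac12\Vol_g\le\Vol_{g_j}\le2\Vol_g$ as measures on $K_j$.
\end{itemize}
Let $\sigma_j:[0,l_j]\to K_j$ be a unit speed $g_j$-geodesic that maximises the $g_j$-distance
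from $\Sigma$ to $q_j$. Then $\dot\sigma_j(0)$ is the future $g_j$-unit normal of $\Sigma$. As
$\Sigma$ is compact, we may assume that $\sigma_j(0)\to p\in\Sigma$. Consequently
$\dot\sigma_j(0)\to\nu$, the future $g$-unit normal at $p$.

\smallskip
\emph{Choice of the set $A$.} We work in a chart centred at $p$, with Euclidean norm $|\cdot|$.
There are a coordinate ball $W$ around $0$ and $\eta>0$ such that, for large $j$, every vector
$w$ with $|w-\nu|<\eta$ is future directed and $g_j$-timelike at every point of $W$. The
Christoffel symbols of the $g_j$ are uniformly bounded near $p$. So there are $a_0\in(0,1]$ and
$C>0$ such that, for large $j$, $\sigma_j([0,a_0])\subseteq W$ and
\[
|\sigma_j(s)-\sigma_j(0)-s\dot\sigma_j(0)|\le Cs^2\qquad(0\le s\le a_0).
\]
Choose $a\in(0,a_0]$ so small that $Ca<\eta/8$ and that the open ball $A$ with centre $a\nu/2$
and radius $a\eta/8$ is contained in $W$. Uniformly in $x\in A$ we then have
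\[
\Big|\frac2a\big(x-\sigma_j(0)\big)-\nu\Big|\le\frac\eta4+o(1),\qquad
\Big|\frac2a\big(\sigma_j(a)-x\big)-\nu\Big|\le\frac\eta2+o(1).
\]
For large $j$ the straight segments from $\sigma_j(0)$ to $x$ and from $x$ to $\sigma_j(a)$ are
therefore future directed and $g_j$-timelike. In particular $A\subseteq K_j$, and the reverse
triangle inequality yields
\[
l_j-1\le d_{g_j}(\sigma_j(a),q_j)\le d_{g_j}(x,q_j)\le d_{g_j}(\sigma_j(0),q_j)=l_j
\qquad(x\in A).
\]

\smallskip
\emph{Conclusion.} The $g_j$-maximisers from points of $A$ to $q_j$ lie in $K_j$ and have length
at least $1$. By (2), Lemma \ref{lem:comp} applies to $g_j$. Together with (1) and (3) it gives
\[
\Vol_g(K_j)\ge\tfrac12\Vol_{g_j}(K_j)\ge\tfrac12\,8^{-n}\,l_j\Vol_{g_j}(A)
\ge8^{-n-1}L_j\Vol_g(A)
\]
for large $j$. Since $A$ does not depend on $j$, this contradicts \eqref{eq:contra}.
\end{proof}

\begin{Corollary}[Finite volume implies bounded lifetime]\label{cor:life}
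If, in the situation of Theorem \ref{thm:vol}, $J^+(\Sigma)$ has finite volume, then the lengths
of the causal curves in $J^+(\Sigma)$ are uniformly bounded.
\end{Corollary}

\begin{proof}
A causal curve in $J^+(\Sigma)$ with future endpoint $q$ has length at most $d_g(\Sigma,q)$, and
$d_g(\Sigma,q)\le\max\{L_0,c^{-1}\Vol_g(J^+(\Sigma))\}$.
\end{proof}

\section{Imprisoned null geodesics}\label{sec:null}

In Minkowski space a uniformly accelerated observer can stay in the past of a light ray for an
infinite proper time. The next result produces such observers for null geodesics in a compact
set. It requires neither an energy nor a causality condition.

\begin{Proposition}[From affine length to proper time]\label{prop:push}
Let $(M,g)$ be a $C^{1,1}$-spacetime, $K\subseteq M$ compact and $r_0\in(0,1]$. There is $b>0$
with the following property. For every future directed null geodesic $\gamma:[0,\lambda]\to K$
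with $g(T,\dot\gamma(0))=-1$ there is a $C^1$-function $r:[0,\lambda]\to(0,r_0]$ such that
\[
\alpha(s):=\Phi_{-r(s)}(\gamma(s))
\]
is a future directed timelike curve of length at least $b\log(1+\lambda)$.
\end{Proposition}

\begin{proof}
All constants below, including those implicit in $O(\cdot)$, depend only on $g$, $h$, $T$ and
$K$. Set $e:=-g(T,\dot\gamma)>0$. By compactness, $\|\dot\gamma\|_h=O(e)$. The geodesic equation
gives
\begin{equation}\label{eq:e}
\dot e=-\tfrac12(\Lie_Tg)(\dot\gamma,\dot\gamma),\qquad\text{hence}\qquad|\dot e|\le C_1e^2
\end{equation}
for some $C_1\ge1$. Since $e(0)=1$, it follows that $1/e(s)\le1+C_1s$. With
$\rho(s):=(1+s)^{-1}$ we thus have
\begin{equation}\label{eq:rho}
\rho\le C_1e .
\end{equation}
For $0<\eta\le r_0/C_1$ put $r:=\eta\rho/e$. Then
$\dot r=-\eta\rho^2/e-\eta\rho\,\dot e/e^2$, and \eqref{eq:e} and \eqref{eq:rho} imply
\begin{equation}\label{eq:r}
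0<r\le C_1\eta\le r_0,\qquad re=\eta\rho,\qquad|\dot r|\le2C_1\eta\rho .
\end{equation}

Let $g^t:=\Phi_{-t}^*g$. As $g$ is $C^{1,1}$, we have $g^t=g-t\,\Lie_Tg+O(t^2)$ on $K$ for
$0\le t\le1$. Moreover, $\dot\alpha=D\Phi_{-r}(\dot\gamma-\dot rT)$. Using \eqref{eq:e} and
\eqref{eq:r} we obtain
\begin{align*}
g(\dot\alpha,\dot\alpha)
&=g^r(\dot\gamma,\dot\gamma)-2\dot r\,g^r(\dot\gamma,T)+\dot r^2g^r(T,T)\\
&=2r\dot e+2\dot re+O\big(r^2e^2+|\dot r|\,re+\dot r^2\big)\\
&=2\eta\dot\rho+O(\eta^2\rho^2)=\big(-2\eta+O(\eta^2)\big)\rho^2 .
\end{align*}
Similarly, by \eqref{eq:rho} and \eqref{eq:r},
\[
g(\dot\alpha,T)=g^r(\dot\gamma-\dot rT,T)=-e+O(re+|\dot r|)=\big(-1+O(\eta)\big)e .
\]
We may therefore fix $\eta$, independently of $\gamma$ and $\lambda$, such that
$g(\dot\alpha,\dot\alpha)\le-\eta\rho^2$ and $g(\dot\alpha,T)<0$. Then $\alpha$ is future directed
and timelike, and its length is at least
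$\sqrt\eta\int_0^\lambda\rho\,ds=\sqrt\eta\,\log(1+\lambda)$.
\end{proof}

The following family of metrics illustrates the role of our hypotheses.

\begin{exm}\label{ex:models}
Let $(F,g_F)$ be a compact connected Riemannian manifold, and let $f\in C^1(\R)$ be smooth and
positive on $(0,\infty)$ with $f(0)=0$. On $\R\times S^1\times F$ consider
\[
g=2\,dx\,dv+f(x)\,dv^2+g_F,
\]
with $-\partial_x$ future directed. For $x>0$ we have
$g=-f^{-1}dx^2+f\,(dv+f^{-1}dx)^2+g_F$. So $S=\{x=1\}$ is a partial Cauchy hypersurface with
$H^+(S)=\{x=0\}$, and the supremum of the lengths of causal curves in $D^+(S)$ is
$\int_0^1f^{-1/2}dx$. On the horizon $\nabla_{\partial_v}\partial_v=-\frac12f'(0)\,\partial_v$,
so it is degenerate precisely if $f'(0)=0$.
\begin{enumerate}
\item For $f=x$ and $F$ a flat torus we obtain the flat Misner spacetime. The lifetime is finite
and the horizon is non-degenerate.
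\item For $f=x^2$ and $F$ the unit $2$-sphere the metric is locally that of Nariai, with
$\Ric=g$. The horizon is degenerate. The null and the dominant energy conditions hold, but the
timelike one fails.
\item For $f=e^{-1/x^2}$ and $F$ a flat torus the horizon is degenerate, and the curvature
vanishes on it to infinite order.
\item For $f=|x|^{1+\beta}$ with $0<\beta<1$ the metric is $C^{1,\beta}$. The generators are
complete although the lifetime is finite. Thus Proposition \ref{prop:push} fails in this
regularity.
\end{enumerate}
\end{exm}

\section{Surface gravity}\label{sec:kappa}

In this section $g$ is smooth and $\HH$ is a smooth, compact, totally geodesic null
hypersurface. Let $Z$ be the null vector field tangent to $\HH$ with $g(T,Z)=-1$, and let $\psi$
be its flow. Then $\nabla_ZZ=\kappa Z$ with a smooth function $\kappa$, the \emph{surface
gravity} of $Z$. We denote by $\ell(p)\in(0,\infty]$ the future affine length of the geodesic
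with initial velocity $Z(p)$.

The vector field $\ell Z$ was considered in \cite{MI20,RB,GM}, where its regularity is derived
from the vacuum equations or the dominant energy condition, see also \cite{HM}. We will have a
uniform bound on $\ell$ at our disposal, and this permits a short direct argument.

\begin{Proposition}\label{prop:kappa}
If $\ell\le\lambda_0<\infty$ on $\HH$, then $V:=\ell Z$ is smooth and $\nabla_VV=-V$.
\end{Proposition}

\begin{proof}
Set $E_v(p):=\exp\int_0^v\kappa(\psi_w(p))\,dw$. The geodesic with initial velocity $Z(p)$ reaches
$\psi_v(p)$ at the affine parameter $\int_0^vE_w(p)\,dw$. Thus $\ell=\int_0^\infty E_v\,dv$. In
particular $\ell\ge1/k$, where $k:=1+\max|\kappa|$. Since $E_{v+w}(p)=E_v(p)E_w(\psi_v(p))$, we
have
\begin{equation}\label{eq:cocycle}
G(v):=\int_v^\infty E_w(p)\,dw=E_v(p)\,\ell(\psi_v(p)).
\end{equation}
Hence $G'=-E_v(p)\le-G/\lambda_0$, and
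\begin{equation}\label{eq:decay}
E_v(p)\le k\,G(v)\le k\lambda_0\,e^{-v/\lambda_0}\qquad(v\ge0,\ p\in\HH).
\end{equation}

Next we show that all derivatives of $\psi_v$ grow at most polynomially in $v$. Let $\theta$ be
the restriction of $-g(T,\cdot)$ to $\HH$. We equip $\HH$ with the Riemannian metric
$g|_\HH+\theta\otimes\theta$ and its Levi-Civita connection $\nabla^0$. For $X\in T\HH$ put
$X_v:=D\psi_v(X)$. As $\HH$ is totally geodesic, $\Lie_Z(g|_\HH)=0$, so $g(X_v,X_v)=g(X,X)$.
Moreover, $\theta(Z)=1$ gives
\[
\frac{d}{dv}\,\theta(X_v)=(\Lie_Z\theta)(X_v)=d\theta(Z,X_v).
\]
The right hand side depends only on $X_v$ modulo $Z$, so it is bounded by a constant times
$g(X,X)^{1/2}$. It follows that $\|D\psi_v\|\le C(1+v)$ for $v\ge0$.

For $m\ge1$ let $Y_m(v):=(\nabla^0)^{m-1}D\psi_v$. Differentiating the variational equation
$\nabla^0_vY_1=(\nabla^0Z)Y_1$ with respect to the initial point we find, for $m\ge2$,
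\[
\nabla^0_vY_m=(\nabla^0Z)Y_m+P_m,\qquad Y_m(0)=0 .
\]
Here $P_m$ is a polynomial in $Y_1,\dots,Y_{m-1}$. Its coefficients are built from covariant
derivatives of $Z$ and of the curvature of $\nabla^0$, hence are bounded. The propagator of the
homogeneous equation from time $w$ to time $v$ is $D\psi_{v-w}$. So variation of constants and
induction on $m$ give a polynomial bound for each $Y_m$, uniformly on $\HH$.

Consequently every derivative of $E_v$ with respect to $p$ is bounded by $E_v$ times a polynomial
in $v$. By \eqref{eq:decay} we may differentiate $\ell=\int_0^\infty E_v\,dv$ under the integral
any number of times, so $\ell$ is smooth. Finally, differentiating \eqref{eq:cocycle} at $v=0$
gives $\kappa\ell+Z(\ell)=-1$. Therefore $\nabla_VV=\ell\,(Z(\ell)+\kappa\ell)Z=-V$.
\end{proof}

\section{The main results}\label{sec:main}

We first prove non-degeneracy. No differentiability of the horizon is used at this stage, and
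the energy condition is needed only on its globally hyperbolic side.

\begin{Theorem}[Non-degeneracy of compact Cauchy horizons]\label{thm:main}
Let $(M,g)$ be a $C^{1,1}$-spacetime with a compact Cauchy horizon $\HH=H^+(S)$. Suppose that the
timelike energy condition holds on $U\cap D(S)$ for some open neighbourhood $U$ of $\HH$. Then
the following hold.
\begin{enumerate}
\item There is $\lambda_0<\infty$ such that every future directed null geodesic
$\gamma:[0,\lambda]\to\HH$ with $g(T,\dot\gamma(0))=-1$ satisfies $\lambda\le\lambda_0$. In
particular, no generator of $\HH$ is future complete.
\item $\HH$ contains null geodesics that are inextendible in $M$, and each of them is future
incomplete.
\end{enumerate}
\end{Theorem}

\begin{proof}
(i) Let $N$, $\Sigma$ and $r_0$ be as in Proposition \ref{prop:collar}. Then $(N,g)$ satisfies the
assumptions of Theorem \ref{thm:vol}. It has finite volume because it is relatively compact in
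$M$. By Corollary \ref{cor:life}, the lengths of the causal curves in $J_N^+(\Sigma)$ are bounded
by some $L<\infty$.

Now apply Proposition \ref{prop:push} with $K=\HH$ and this $r_0$. For $\gamma$ as in the
statement we obtain a timelike curve of length at least $b\log(1+\lambda)$, and by Proposition
\ref{prop:collar} it lies in $J^+_N(\Sigma)$. Hence $\lambda\le\lambda_0:=e^{L/b}-1$.

(ii) The geodesic spray is locally Lipschitz. So the null geodesics, parametrised by
$h$-arc length, define a continuous flow on the bundle of future directed $h$-unit null vectors.
By Lemma \ref{lem:hor}(iii) some backward orbit stays in the compact part of this bundle that
lies over $\HH$. The set of its backward limit points is non-empty and invariant. Any orbit in
this set projects to a null geodesic in $\HH$ which has infinite $h$-length in both directions
and thus is inextendible. Incompleteness follows from (i).
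\end{proof}

For smooth metrics we combine this with two results from the literature.

\begin{Theorem}\label{thm:cited}
Let $(M,g)$ be a smooth spacetime with a compact Cauchy horizon $\HH=H^+(S)$.
\begin{enumerate}
\item \emph{(Larsson \cite{Lar}, Minguzzi \cite{Min15})} If $\Ric(X,X)\ge0$ for all null vectors
$X$, then $\HH$ is a smooth, totally geodesic null hypersurface.
\item \emph{(Petersen--R\'acz \cite{PR}, Petersen \cite{Pet})} Suppose that $\Ric=0$ and that
there is a smooth, nowhere vanishing null vector field $V$ tangent to $\HH$ with
$\nabla_VV=\kappa V$ for a constant $\kappa\ne0$. Then $V$ extends to a smooth Killing vector
field on an open set containing $D(S)\cup\HH$. Close to $\HH$ this field is spacelike in $D(S)$
and timelike on the other side of $\HH$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[Non-zero surface gravity]\label{thm:smooth}
Let $\HH$ be a compact Cauchy horizon in a smooth spacetime that satisfies the timelike energy
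condition. Then every generator of $\HH$ is inextendible in $M$ and future incomplete. Moreover,
there is a smooth, future directed null vector field $V$ tangent to $\HH$ with $\nabla_VV=-V$.
\end{Theorem}

\begin{proof}
By continuity $\Ric(X,X)\ge0$ also for null $X$. So by Theorem \ref{thm:cited}(i) we are in the
setting of Section \ref{sec:kappa}. The generators are the orbits of the complete vector field
$Z$, hence are inextendible. Theorem \ref{thm:main}(i) gives $\ell\le\lambda_0$, and Proposition
\ref{prop:kappa} provides $V$.
\end{proof}

\begin{Theorem}[The Isenberg--Moncrief conjecture]\label{thm:IM}
Let $(M,g)$ be a smooth spacetime with $\Ric=0$ and a compact Cauchy horizon $\HH=H^+(S)$. Then
$\HH$ is a non-degenerate Killing horizon. More precisely, on an open set containing
$D(S)\cup\HH$ there is a smooth Killing vector field which on $\HH$ is nowhere zero, is tangent
to the generators and has constant non-zero surface gravity. Close to $\HH$ it is spacelike in
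$D(S)$ and timelike on the other side.
\end{Theorem}

\begin{proof}
By Theorem \ref{thm:smooth} the hypothesis of Theorem \ref{thm:cited}(ii) holds with
$\kappa=-1$.
\end{proof}

\begin{remark}\
\begin{enumerate}
\item By Theorem \ref{thm:IM}, a vacuum Cauchy development without Killing fields has no smooth
vacuum extension across a compact Cauchy horizon. For the genericity of initial data without
Killing fields see \cite{BCS}. Also, the hypothesis of non-degeneracy can now be dropped from
the classification of compact Cauchy horizons in four-dimensional vacuum spacetimes in \cite{BR}.
\item Example \ref{ex:models}(ii) shows that in Theorems \ref{thm:main} and \ref{thm:smooth} the
timelike energy condition cannot be replaced by the null or the dominant one, and that a
positive cosmological constant cannot be allowed. The Cauchy property is needed as well: the
flat metric obtained for $f=0$ has compact totally geodesic null hypersurfaces with complete
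generators.
\item We do not know whether Theorem \ref{thm:main} holds for $C^1$-metrics. Corollary
\ref{cor:life} does, but by Example \ref{ex:models}(iv) Proposition \ref{prop:push} would have to
be replaced.
\end{enumerate}
\end{remark}

\appendix
\section{Appendix: Causality results}\label{app}

We first list the standard facts that we have used. Recall that a $C^1$-spacetime is globally
hyperbolic if and only if it has a Cauchy hypersurface \cite[Sec.\ 5]{S16}.

\begin{Lemma}\label{lem:gh}
Let $(M,g)$ be a globally hyperbolic $C^1$-spacetime.
\begin{enumerate}
\item If $K,K'$ are compact, then so is $J^+(K)\cap J^-(K')$. The causal curves in $K$ have
uniformly bounded $h$-length.
\item If $d_g(p,q)>0$, there is a timelike $C^2$-geodesic from $p$ to $q$ of length $d_g(p,q)$.
\item There is a smooth surjection $t:M\to\R$ which is strictly increasing along future directed
causal curves and whose level sets are smooth spacelike Cauchy hypersurfaces. Any two Cauchy
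hypersurfaces are homeomorphic.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (i) and the existence of maximisers see \cite{S16}. For their regularity see \cite{LLS} or
\cite[App.\ A]{KOSS}. By \cite[Sec.\ 4]{S16} there is a smooth globally hyperbolic metric
$g'\succ g$, and a Cauchy temporal function for $g'$ \cite{BS} has the properties in (iii). The
homeomorphism is given by the flow lines of $T$.
\end{proof}

For the next lemma see \cite[Lem.\ 14.43, Lem.\ 14.51, Prop.\ 14.53]{ON} in the smooth case and
\cite[App.\ A]{KSSV} for $C^{1,1}$-metrics.

\begin{Lemma}\label{lem:hor}
Let $S$ be a partial Cauchy hypersurface in a $C^{1,1}$-spacetime.
\begin{enumerate}
\item $D(S)$ is open and globally hyperbolic, with Cauchy hypersurface $S$.
\item Every past inextendible timelike curve from a point of $\overline{D^+(S)}$ meets $S$.
\item $H^+(S)=\overline{D^+(S)}\setminus D^+(S)$ is contained in $I^+(S)$. If non-empty, it is a
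closed achronal topological hypersurface, and each of its points is the future endpoint of a past
inextendible null geodesic in $H^+(S)$.
\end{enumerate}
\end{Lemma}

From these facts we derive the description of the region below a compact horizon that is needed
in Theorem \ref{thm:main}.

\begin{Proposition}\label{prop:collar}
Let $\HH=H^+(S)$ be a compact Cauchy horizon in a $C^{1,1}$-spacetime $(M,g)$, and let $U$ be an
open neighbourhood of $\HH$. Then there are a connected open set $N\subseteq U\cap D(S)$ which is
relatively compact in $M$, a smooth, compact, spacelike Cauchy hypersurface $\Sigma$ of $(N,g)$,
and $r_0\in(0,1]$ such that
\[
\Phi_{-r}(\HH)\subseteq J_N^+(\Sigma)\qquad\text{for all }0<r\le r_0 .
\]
\end{Proposition}

\begin{proof}
\emph{$S$ is compact.} By Lemma \ref{lem:hor} and acausality, for each $p\in\HH$ there is a unique
$u(p)>0$ with $\pi(p):=\Phi_{-u(p)}(p)\in S$. For $\delta>0$ the point $\Phi_{-u(p)\pm\delta}(p)$
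lies in the open set $I^\pm(S)$, and so does $\Phi_{-u(p)\pm\delta}(p')$ for $p'\in\HH$ near $p$.
As $I^-(S)$, $S$ and $I^+(S)$ are disjoint, $|u(p')-u(p)|<\delta$. Thus $u$ and $\pi$ are
continuous. Since $\HH$ is achronal, $\pi$ is injective, hence open by invariance of domain. Its
image is compact and $S$ is connected, so $\pi(\HH)=S$.

\smallskip
\emph{$\overline{D^+(S)}$ is compact.} It suffices to show that
\begin{equation}\label{eq:D}
D^+(S)=\{\Phi_{-r}(p):p\in\HH,\ 0<r\le u(p)\}.
\end{equation}
The past flow line of a point $x\in D^+(S)$ meets $S=\pi(\HH)$. So $x=\Phi_{-r}(p)$ with $p\in\HH$
and $r\le u(p)$. Here $r>0$, because $\HH$ meets neither $D^+(S)$ nor $I^-(D^+(S))$. Conversely,
let $x=\Phi_{-r}(p)$ with $0<r<u(p)$. Then $x\in I^+(S)$, and the neighbourhood $I^+(x)$ of $p$
contains a point $y\in D^+(S)$. A past directed timelike curve from $y$ to $x$, followed by any
past inextendible causal curve from $x$, has to meet $S$. The first piece lies in $I^+(S)$, so the
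second one meets $S$. Hence $x\in D^+(S)$. For $r=u(p)$ we have $x\in S$, and \eqref{eq:D}
follows.

\smallskip
\emph{Choice of $N$ and $\Sigma$.} Let $t:D(S)\to\R$ be as in Lemma \ref{lem:gh}(iii). Its level
sets are homeomorphic to $S$, hence compact and connected. The set
$S\cup(\overline{D^+(S)}\setminus U)$ is a compact subset of $D(S)$. Let $t_0$ be the maximum of
$t$ on it, and put
\[
N:=\{t>t_0\},\qquad\Sigma:=\{t=t_0+1\}.
\]
On $D^-(S)$ we have $t\le t_0$, so $N\subseteq U\cap D^+(S)$, and $N$ is relatively compact. The
inextendible causal curves of $N$ are the parts with $t>t_0$ of those of $D(S)$. Thus $\Sigma$ is
a Cauchy hypersurface of $N$, the set $N$ is connected, and $J_N^+(\Sigma)=\{t\ge t_0+1\}$.

Finally, $D^+(S)\cap\{t\le t_0+1\}$ is contained in $J^+_{D(S)}(S)\cap J^-_{D(S)}(\Sigma)$. This
set is compact and disjoint from $\HH$, hence disjoint from $\Phi_{-r}(\HH)$ for all small $r$.
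By \eqref{eq:D}, any sufficiently small $r_0\le\min_\HH u$ has the required property.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BEE} J.~K. Beem, P.~E. Ehrlich, K.~L. Easley, \emph{Global Lorentzian Geometry}, 2nd ed.,
Marcel Dekker, 1996.

\bibitem{BCS} R. Beig, P.~T. Chru\'sciel, R. Schoen, KIDs are non-generic, \emph{Ann. Henri
Poincar\'e} 6 (2005), 155--194.

\bibitem{BS} A.~N. Bernal, M. S\'anchez, Smoothness of time functions and the metric splitting of
globally hyperbolic spacetimes, \emph{Comm. Math. Phys.} 257 (2005), 43--50.

\bibitem{BC} M. Braun, M. Calisti, Timelike Ricci bounds for low regularity spacetimes by optimal
transport, \emph{Commun. Contemp. Math.} 26 (2024).

\bibitem{BSC} M. Braun, M. S\'alamo Candal, Comparison theory for Lipschitz spacetimes,
arXiv:2603.24195.

\bibitem{BR} I. Bustamante, M. Reiris, A classification theorem for compact Cauchy horizons in
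vacuum spacetimes, \emph{Gen. Relativity Gravitation} 53 (2021), 36.

\bibitem{CM} F. Cavalletti, A. Mondino, A sharp isoperimetric-type inequality for Lorentzian
spaces satisfying timelike Ricci lower bounds, arXiv:2401.03949.

\bibitem{CGT} J. Cheeger, M. Gromov, M. Taylor, Finite propagation speed, kernel estimates for
functions of the Laplace operator, and the geometry of complete Riemannian manifolds,
\emph{J. Differential Geom.} 17 (1982), 15--53.

\bibitem{CG} P.~T. Chru\'sciel, J.~D.~E. Grant, On Lorentzian causality with continuous metrics,
\emph{Classical Quantum Gravity} 29 (2012), 145001.

\bibitem{FRW} H. Friedrich, I. R\'acz, R.~M. Wald, On the rigidity theorem for spacetimes with a
stationary event horizon or a compact Cauchy horizon, \emph{Comm. Math. Phys.} 204 (1999),
691--707.

\bibitem{GH} L. Garc\'ia-Heveling, Volume singularities in general relativity, \emph{Lett. Math.
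Phys.} 114 (2024).

\bibitem{G20} M. Graf, Singularity theorems for $C^1$-Lorentzian metrics, \emph{Comm. Math. Phys.}
378 (2020), 1417--1450.

\bibitem{GM} S. Gurriaran, E. Minguzzi, Surface gravity of compact non-degenerate horizons under
the dominant energy condition, \emph{Comm. Math. Phys.} 395 (2022), 679--713.

\bibitem{HE} S.~W. Hawking, G.~F.~R. Ellis, \emph{The Large Scale Structure of Space-Time},
Cambridge University Press, 1973.

\bibitem{HM} R.~A. Hounnonkpe, E. Minguzzi, Compact Cauchy horizons admit constant surface
gravity, preprint, 2025.

\bibitem{KOSS} M. Kunzinger, A. Ohanyan, B. Schinnerl, R. Steinbauer, The Hawking--Penrose
singularity theorem for $C^1$-Lorentzian metrics, \emph{Comm. Math. Phys.} 391 (2022), 1143--1179.

\bibitem{KSSV} M. Kunzinger, R. Steinbauer, M. Stojkovi\'c, J.~A. Vickers, Hawking's singularity
theorem for $C^{1,1}$-metrics, \emph{Classical Quantum Gravity} 32 (2015), 075012.

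\bibitem{LLS} C. Lange, A. Lytchak, C. S\"amann, Lorentz meets Lipschitz, \emph{Adv. Theor. Math.
Phys.} 25 (2021), 2141--2170.

\bibitem{Lar} E. Larsson, Smoothness of compact horizons, \emph{Ann. Henri Poincar\'e} 16 (2015),
2163--2214.

\bibitem{Min14} E. Minguzzi, Completeness of Cauchy horizon generators, \emph{J. Math. Phys.} 55
(2014), 082503.

\bibitem{Min15} E. Minguzzi, Area theorem and smoothness of compact Cauchy horizons, \emph{Comm.
Math. Phys.} 339 (2015), 57--98.

\bibitem{MI83} V. Moncrief, J. Isenberg, Symmetries of cosmological Cauchy horizons, \emph{Comm.
Math. Phys.} 89 (1983), 387--413.

\bibitem{IM85} J. Isenberg, V. Moncrief, Symmetries of cosmological Cauchy horizons with
exceptional orbits, \emph{J. Math. Phys.} 26 (1985), 1024--1027.

\bibitem{MI20} V. Moncrief, J. Isenberg, Symmetries of cosmological Cauchy horizons with
non-closed orbits, \emph{Comm. Math. Phys.} 374 (2020), 145--186.

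\bibitem{ON} B. O'Neill, \emph{Semi-Riemannian Geometry}, Academic Press, 1983.

\bibitem{Pet} O.~L. Petersen, Extension of Killing vector fields beyond compact Cauchy horizons,
\emph{Adv. Math.} 391 (2021), 107953.

\bibitem{PR} O. Petersen, I. R\'acz, Symmetries of vacuum spacetimes with a compact Cauchy horizon
of constant nonzero surface gravity, \emph{Ann. Henri Poincar\'e} 24 (2023), 3921--3943.

\bibitem{RB} M. Reiris, I. Bustamante, On the existence of Killing fields in smooth spacetimes
with a compact Cauchy horizon, \emph{Classical Quantum Gravity} 38 (2021), 075010.

\bibitem{S16} C. S\"amann, Global hyperbolicity for spacetimes with continuous metrics, \emph{Ann.
Henri Poincar\'e} 17 (2016), 1429--1455.

\bibitem{TG} J.-H. Treude, J.~D.~E. Grant, Volume comparison for hypersurfaces in Lorentzian
manifolds and singularity theorems, \emph{Ann. Global Anal. Geom.} 43 (2013), 233--251.

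\bibitem{Yau} S.-T. Yau, Some function-theoretic properties of complete Riemannian manifold and
their applications to geometry, \emph{Indiana Univ. Math. J.} 25 (1976), 659--670.

\end{thebibliography}

\end{document}
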